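# The logarithmic threshold for the Allen–Cahn equation: a counterexample to the Gui–Liu–Wei conjecture and a sharp half-space theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gui, Liu and Wei conjectured that every two-end solution of the Allen–Cahn equation in $\mathbb R^3$ has logarithmic growth rate greater than $\sqrt2$. We disprove this: every rate slightly below $\sqrt2$ occurs. In dimensions $n\ge4$ we determine the corresponding threshold exactly, among all entire solutions. If the zero set in $B_R$ stays above height $-A\log R$, then the energy density at infinity is an integer $k\le1+\sqrt2A$, and this bound is attained for every $k$. In particular, $A<1/\sqrt2$ forces the solution to be one-dimensional.

## 1. Introduction

We study bounded entire solutions of
$$\Delta u=W'(u),\qquad W(u)=\tfrac14(1-u^2)^2,\qquad x=(y,z)\in\mathbb R^m\times\mathbb R=\mathbb R^n.\tag{1}$$
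Nonconstant solutions satisfy $|u|<1$. Throughout,
$$r=|y|,\qquad \mu=\sqrt2,\qquad H(z)=\tanh(z/\sqrt2),\qquad \sigma=\int_{\mathbb R}H'^2=\tfrac{2\sqrt2}{3}.$$

### Two-end solutions in $\mathbb R^3$

Following Gui, Liu and Wei [6], a *two-end solution with growth rate* $\kappa>0$ is a solution $u(r,z)$ in $\mathbb R^3$, even in $z$, such that for some constant $c$
$$\sup_{z\ge0}|u(r,z)-H(z-\kappa\log r-c)|\to0\qquad(r\to\infty).$$
They proved existence for every $\kappa>\sqrt2$ and nonexistence for $\kappa\le1/\sqrt2$. After their Theorem 2 they conjectured nonexistence in the remaining range $(1/\sqrt2,\sqrt2]$.

Liang and Yang [12] extended the nonexistence theorem to nonsymmetric solutions. Florit-Simon [5] showed that, under finite Morse index and quadratic energy growth, the rates of consecutive ends differ by more than $\sqrt2$. Liu, Wang, Wei and Wu [13] removed the energy hypothesis. For two-end solutions these results again give $\kappa>1/\sqrt2$. To my knowledge the conjecture has remained open.

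**Theorem A.** *There is $\eta>0$ such that every $\kappa\in(\sqrt2-\eta,\sqrt2)$ is the growth rate of a two-end solution. More precisely, for every small $\varepsilon>0$ there is a two-end solution with $1+u(0)=4\varepsilon/\sqrt6+O(\varepsilon^2)$ and*
$$\kappa=\sqrt2-\frac{\sqrt2}{3}\,\varepsilon^2\log\frac1\varepsilon+O(\varepsilon^2).\tag{2}$$

Solutions with the same leading-order shape, and with $\kappa=\sqrt2+o(1)$, were constructed by Agudelo, del Pino and Wei [1]. In [6] their rates are described as lying above $\sqrt2$. The leading order does not determine on which side the rate lies. What is new here is the second term of (2), and in particular its sign.

### The half-space problem

Hamel, Liu, Sicbaldi, Wang and Wei [7] proved for $n\le3$ that a nonconstant solution whose zero set lies in a half-space is one-dimensional. Lee [10] recently proved this for all $n$, using moving planes. We allow the zero set to leave every half-space, and find the optimal rate.

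Let $e=\frac12|\nabla u|^2+W(u)$, let $\omega_m$ be the volume of the unit ball of $\mathbb R^m$, and put
$$\Theta(R)=\frac1{\sigma\omega_mR^m}\int_{B_R}e,\qquad D(R)=\sup\big(\{0\}\cup\{-z:\ (y,z)\in B_R,\ u(y,z)=0\}\big).$$
By Modica's monotonicity formula, $\Theta_\infty=\lim_{R\to\infty}\Theta(R)$ exists in $[0,\infty]$.

**Theorem B.** *Let $n\ge2$ and let $u$ be a nonconstant bounded solution of (1) with*
$$A:=\liminf_{R\to\infty}\frac{D(R)}{\log R}<\infty.$$
*Then $\Theta_\infty$ is a positive integer and $\Theta_\infty\le1+\sqrt2A$. If $A<1/\sqrt2$, then $u=\pm H(z-c)$ for some $c$.*

No symmetry, stability, index or energy assumption is made. Lee's theorem is the case of bounded $D$.

**Theorem C.** *For every $n\ge4$ and $k\ge2$ there is a solution with $\Theta_\infty=k$ and $D(R)=\frac{k-1}{\sqrt2}\log R+O(1)$.*

Thus Theorem B is optimal for every $n\ge4$ and every multiplicity. Examples with two logarithmic ends in these dimensions are due to [2]. In $\mathbb R^3$, Theorems A and B place the optimal rigidity constant in $[1/\sqrt2,\sqrt2)$. I do not determine it.

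### Method

The key idea comes from del Pino, Kowalczyk, Pacard and Wei [3]: nearly parallel layers are governed by a Toda system, obtained by projecting the equation on translation modes line by line. It was adapted to (1) in [4, 1, 2].

Sections 2–4 give a short version of this reduction and prove Theorem C. Section 5 carries it one order beyond the Toda system and proves Theorem A. Section 6 is independent of the others. It turns the Toda repulsion into an inequality for arbitrary solutions and proves Theorem B.

## 2. The reduction

For functions of $z$, write $\langle\cdot,\cdot\rangle$ for the $L^2(\mathbb R)$ product and $|g|_*=\|g\|_2+\|g\|_\infty$. Let $U(f,z)$ be smooth on $\Omega\times\mathbb R$, where $\Omega\subset\mathbb R^\ell$ is open. Denote its $f$-derivatives by $Z_i,Z_{ij},Z_{ijl}$, and set
$$E=U_{zz}-W'(U),\qquad M_{ij}=\langle Z_i,Z_j\rangle .$$
In our examples $Z_i$, $E$ and their derivatives decay exponentially in $z$, locally uniformly in $f$. We assume the following, uniformly on $\Omega$.

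* **(P1)** $U$ is bounded, $Z_i,Z_{ij},Z_{ijl}$ are bounded in $L^1\cap L^\infty(\mathbb R)$, and $M\ge cI$.
* **(P2)** $\int(\phi_z^2+W''(U)\phi^2)\,dz+\sum_i\langle\phi,Z_i\rangle^2\ge c\|\phi\|_2^2$ for $\phi\in H^1(\mathbb R)$.

If the family $U$ is even in $z$, we work only with even functions and require (P2) only for these.

Fix $\beta\in(0,1]$ and put
$$\rho=\frac{\varepsilon^2}{1+\varepsilon^2r^2},\qquad\omega=\rho^\beta .$$

**Proposition 1.** *Fix $K$ and let $\varepsilon$ be small. Suppose $f\in C^2(\mathbb R^m;\Omega)$ satisfies*
$$|\nabla f|^2+|\Delta f|+|E(f)|_*+|\partial_fE(f)|_*\le K\omega.\tag{3}$$
*Write $U=U(f(y),z)$. There is a unique $\phi$ with $|\phi(y,\cdot)|_*\le C\omega$ such that*
$$\Delta(U+\phi)-W'(U+\phi)=\sum_ip_iZ_i,\qquad p_i=\langle\phi,Z_i\rangle.\tag{4}$$
*Its $C^{1,1/2}$ norm on unit balls is $O(\omega)$. Put $\psi_{ij}=\langle\phi,Z_{ij}\rangle$, $N=3U\phi^2+\phi^3$, and*
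$$G_i=\langle\Delta_yU+E,Z_i\rangle-2\sum_j\operatorname{div}(\psi_{ij}\nabla f_j)+\Big[\langle\phi,\Delta_yZ_i+\partial_{f_i}E\rangle-\langle N,Z_i\rangle\Big].\tag{5}$$
*Then $|\psi|+|\nabla\psi|\le C\omega$, and the bracket is $O(\omega^2)$. If $G\equiv0$, then $U+\phi$ solves (1). All constants are independent of $\varepsilon$.*

*Proof.* Let $\|g\|_\omega=\sup_y|g(y,\cdot)|_*/\omega(y)$. Consider first the linear equation
$$\mathcal L\phi:=-\Delta\phi+W''(U)\phi+\sum_i\langle\phi,Z_i\rangle Z_i=g .$$
If $g$ has bounded support in $y$, then (P2) and the Lax–Milgram theorem give a solution in $H^1(\mathbb R^n)$, hence in $H^2$. Put $\Phi(y)=\|\phi(y,\cdot)\|_2$. By (P2),
$$\langle\Delta_y\phi,\phi\rangle\ge c\Phi^2-\|g(y,\cdot)\|_2\Phi.$$
Kato's inequality therefore gives $-\Delta\Phi+c\Phi\le\|g\|_\omega\,\omega$ weakly. Since $|\Delta\omega|\le C\varepsilon^2\omega$, comparison yields $\Phi\le C\|g\|_\omega\,\omega$.

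This bounds the nonlocal term of $\mathcal L$ pointwise. Interior estimates then bound the $C^{1,1/2}$ norm of $\phi$ on unit balls by $C\|g\|_\omega\,\omega$. Truncating $g$ and passing to the limit gives the same conclusions whenever $\|g\|_\omega<\infty$. The inequality for $\Phi$ also gives uniqueness among solutions with $\Phi$ bounded.

Equation (4) reads $\mathcal L\phi=\Delta_yU+E-N(\phi)$. By (3), $\|\Delta_yU+E\|_\omega\le C$. On bounded sets, $N$ has Lipschitz constant $O(\varepsilon^{2\beta})$ in this norm. The contraction principle gives $\phi$. The bounds on $\psi$ and on the bracket follow from (P1) and (3).

Finally, we have
$$\langle\Delta_y\phi,Z_i\rangle=\Delta p_i-2\operatorname{div}\langle\phi,\nabla_yZ_i\rangle+\langle\phi,\Delta_yZ_i\rangle,$$
$$\langle\phi_{zz}-W''(U)\phi,Z_i\rangle=\langle\phi,\partial_{f_i}E\rangle.$$
Testing (4) with $Z_i$ thus gives $\Delta p+G=Mp$. If $G=0$, then $|p|^2$ is subharmonic and tends to $0$ at infinity, so $p=0$. ∎

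## 3. Two families of profiles

### Case I: two symmetric layers

Here $m=2$, $\ell=1$, $\beta=1$, and $\Omega=(f_*,\infty)$ with $f_*$ large. Put
$$\delta=e^{-2\mu f},\qquad X=e^{\mu(z-f)}+e^{-\mu(z+f)},\qquad S=X+8\delta,\qquad U=\frac{S-1}{S+1}.$$
Using $X_{zz}=2X$ and $X_z^2=2(X^2-4\delta)$, we compute
$$E=\frac{2\big[(1+S)S_{zz}-2S_z^2+2S(S-1)\big]}{(1+S)^3}=\frac{96\delta X+256\delta^2}{(1+S)^3},\qquad Z=-\frac{2\mu(X+16\delta)}{(1+S)^2}.\tag{6}$$
The term $8\delta$ in $S$ cancels an error of size $\delta$ that would otherwise fill the whole gap between the layers. This keeps logarithms out of the remainders below.

For $z\ge0$ let $s=e^{\mu(z-f)}\ge\sqrt\delta$. Then
$$X=s+\delta/s,\qquad s\le S\le3s,\qquad H(z-f)=\frac{s-1}{s+1}.$$
Hence $U=H(|z|-f)+O(\sqrt\delta)$. Each $f$-derivative of $S$ is $O(S)$, so each $f$-derivative of $U$ is $O(e^{-\mu||z|-f|})$. Likewise $|E|+|\partial_fE|\le C\delta e^{-\mu||z|-f|}$.

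**Lemma 2.** *With $\Lambda=\log(1/\delta)$ and $M'=dM/df$,*
$$M=2\sigma+8\mu\delta\Lambda+O(\delta),\qquad M'=-32\delta\Lambda+O(\delta),$$
$$\langle E,Z\rangle=-32\delta-384\delta^2\Lambda+O(\delta^2).$$

*Proof.* Let $g_p(x)=x^2/(1+x)^p$. By (6), each of $Z^2$, $\partial_f(Z^2)$ and $EZ/\delta$ is a rational function of $(X,\delta)$. Setting its second argument to $0$ changes it by $O(\delta X/(1+X)^2)$, which has integral $O(\delta)$. Therefore
$$M=8\int g_4(X)\,dz+O(\delta),\qquad M'=-8\mu\int Xg_4'(X)\,dz+O(\delta),$$
$$\langle E,Z\rangle=-192\mu\delta\int g_5(X)\,dz+O(\delta^2).$$
Let $g$ be one of $g_4$, $\frac12xg_4'$, $g_5$. Then $g(0)=0$, $g'(s)=2s+O(s^2)$, and $g',g''$ are bounded. Hence
$$\begin{aligned}\int_{\mathbb R}g(X)\,dz&=\mu\int_{\sqrt\delta}^\infty\Big(g(s)+g'(s)\frac\delta s+O\Big(\frac{\delta^2}{s^2}\Big)\Big)\frac{ds}s\\&=\mu\Big(\int_0^\infty g(s)\frac{ds}s+\delta\Lambda\Big)+O(\delta).\end{aligned}$$
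The last integral equals $\frac16$, $0$ and $\frac1{12}$, respectively. ∎

In this case we put $F(f)=12\mu\delta$ and $a=2\sigma$.

### Case II: $k$ layers

Here $m\ge3$, $\ell=k$, $\beta=3/4$, and $\Omega=\{f:f_{j+1}-f_j>f_*\text{ for all }j\}$. Put
$$H_j=H(z-f_j),\qquad U=-1+\sum_{j=1}^k(-1)^{j-1}(1+H_j),$$
so that $Z_j=(-1)^jH_j'$. Let
$$\delta_j=e^{-\mu(f_{j+1}-f_j)},\qquad\delta_0=\delta_k=0,\qquad\delta=\max_j\delta_j.$$

Let $I_i$ be the interval on which $f_i$ is the nearest of the $f_j$, and write $\zeta=z-f_i$. On $I_i$ we have $(-1)^{i-1}U=H_i+\theta$, where $\theta$ is a signed sum of the tails of the other layers. Set $\bar\theta=\sum_{j\ne i}e^{-\mu|z-f_j|}$. Then
$$\bar\theta\le C\min(\delta^{1/2},\delta e^{\mu|\zeta|}),\qquad\theta''=2\theta+O(\bar\theta^2),$$
$$\theta=2\delta_{i-1}e^{-\mu\zeta}-2\delta_ie^{\mu\zeta}+O(\bar\theta^2+\delta\bar\theta).$$
Since $2-W''(H)=3\mu H'$, it follows that
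$$(-1)^{i-1}E=3\mu H_i'\theta+O(\bar\theta^2)\quad\text{on }I_i.\tag{7}$$
Also $\partial_{f_j}E=(W''(H_j)-W''(U))Z_j$. Thus $E$ and $\partial_fE$ are bounded by
$$C\sum_{j\ne l}e^{-\mu|z-f_j|-\mu|z-f_l|},$$
which is $O(\delta)$ in $L^\infty$ and $O(\delta^{3/4})$ in $L^1$.

Multiply (7) by $H_i'$ and integrate, using $\bar\theta^2\le C\delta^{5/4}e^{\mu|\zeta|/2}$ and $\int H'^2e^{\pm\mu\zeta}d\zeta=4\mu/3$. The complement of $I_i$ contributes $O(\delta^{3/2})$. We obtain
$$\langle E,Z_i\rangle=-16(\delta_{i-1}-\delta_i)+O(\delta^{5/4}).$$
In this case we put $F_i(f)=12\mu(\delta_{i-1}-\delta_i)$ and $a=\sigma$.

### Properties common to both cases

In both cases (P1) holds. Using $\int H'H''=0$ in Case II, we also have
$$\begin{gathered}|E|_*+|\partial_fE|_*\le C\delta^\beta,\qquad \langle E,Z_i\rangle=-aF_i+O(\delta^{5/4}),\\ M=aI+O(\delta^{3/4}),\qquad\langle Z_{jl},Z_i\rangle=O(\delta^{3/4}).\end{gathered}\tag{8}$$

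To check (P2), recall that $-\partial_z^2+W''(H)$ is nonnegative, with kernel spanned by $H'$ and a spectral gap. Take a partition of unity $\sum\chi_j^2=1$, with one function for each layer, varying only in the middle thirds of the gaps. The localization formula gives, as $f_*\to\infty$,
$$\int(\phi_z^2+W''(U)\phi^2)\ge(c-o(1))\|\phi\|_2^2-\sum_j\langle\phi,H_j'\rangle^2 .$$
This is (P2) in Case II. In Case I the layers lie at $\pm f$, the two inner products agree for even $\phi$, and $Z=-H_1'-H_2'+o(1)$ in $L^2$. So (P2) holds there too.

## 4. Solving the reduced equation

Put $t=\varepsilon r$. We start from a radial solution $f^\varepsilon$ of the Toda system $\Delta f=F(f)$, and write $F'(f^\varepsilon)=-\varepsilon^2V(t)$.

In Case I take
$$f^\varepsilon=\frac1\mu\log\frac{\sqrt6(1+t^2)}\varepsilon,\qquad\delta(f^\varepsilon)=\frac{\varepsilon^2}{6(1+t^2)^2},\qquad V=\frac8{(1+t^2)^2}.\tag{9}$$

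In Case II let $w(t)$ be the regular radial solution of $\Delta w+e^w=0$ in $\mathbb R^m$ with $w(0)=0$. It is classical that $t^2e^w\to2(m-2)$ and $tw'\to-2$ as $t\to\infty$ [9]. Take
$$f_j^\varepsilon=b_j-\frac1\mu\Big(j-\frac{k+1}2\Big)\big(w(t)+2\log\varepsilon\big),\qquad e^{-\mu(b_{j+1}-b_j)}=\frac{j(k-j)}{48}.$$
Substitution shows that $\Delta f^\varepsilon=F(f^\varepsilon)$ and $V=e^wB$, where
$$(Bh)_j=\tfrac12\big[(j-1)(k-j+1)(h_j-h_{j-1})-j(k-j)(h_{j+1}-h_j)\big].$$
The matrix $B$ is symmetric. It maps the polynomial $j^l$ to $\frac12l(l+1)j^l$ plus terms of lower degree. Its eigenvalues are therefore $\frac12l(l+1)$ for $0\le l<k$, and its kernel consists of the constant vectors.

Let $\mathcal Q$ be the Banach space of continuous $q:[0,\infty)\to\mathbb R^\ell$ with $\|q\|=\sup(1+t)^{9/4}|q|<\infty$. Let $h=h[q]$ solve
$$h''+\frac{m-1}th'+Vh=q,\qquad h(0)=h'(0)=0.$$

**Lemma 3.** *In both cases, $(1+t)|h'|+(1+t)^2|\Delta h|\le C\|q\|$. Moreover:*

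* *In Case I, $|h|\le C\|q\|\log(2+t)$, and $h=\alpha(q)\log t+\mathrm{const}+o(1)$ at infinity, where $\alpha$ is a bounded linear functional.*
* *In Case II, $|h|\le C\|q\|$ and $|h_{j+1}-h_j|\le C\|q\|(1+t)^{-1/4}$.*

*Proof.* In Case I,
$$h(t)=\int_0^ts\log(t/s)\,(q-Vh)\,ds.$$
Gronwall's inequality gives the logarithmic bound. Then $q-Vh=O(\|q\|(1+t)^{-9/4})$, and the remaining claims follow from the same formula.

In Case II, diagonalize $B$. For the kernel component, direct integration gives $|h'|\le C\|q\|(1+t)^{-5/4}$. For an eigenvalue $\lambda\ge1$, put $\tau=\log t$. The equation becomes
$$h_{\tau\tau}+(m-2)h_\tau+\big(2\lambda(m-2)+o(1)\big)h=O(\|q\|e^{-\tau/4}).$$
The characteristic roots of the limiting equation have real part at most $-1/2$. Hence $|h|+|h_\tau|\le C\|q\|e^{-\tau/4}$ for $\tau\ge0$. ∎

**Proposition 4.** *There is $\varepsilon_0>0$ such that for each $\varepsilon\le\varepsilon_0$ there is $q$ with $\|q\|\le C\varepsilon^{1/2}$ for which $f=f^\varepsilon+h[q](\varepsilon r)$ satisfies (3) and $G=0$. For every $\varepsilon_1\in(0,\varepsilon_0)$, some connected set of such pairs $(\varepsilon,q)$ meets both $\{\varepsilon=\varepsilon_1\}$ and $\{\varepsilon=\varepsilon_0\}$.*

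*Proof.* Let $\|q\|\le\eta_0$, where $\eta_0$ is so small that $e^{2\mu|h|}\le(2+t)^{1/2}$ in Case I and $|h|\le1$ in Case II. Then $\delta(f)\le C\rho$, so $f$ takes values in $\Omega$ for small $\varepsilon$. By Lemma 3 and (8), condition (3) holds with a fixed $K$. Proposition 1 gives $\phi$, which is radial in $y$ by uniqueness.

Collecting the terms containing $\Delta f$ in (5), we write
$$G=(M-\psi)\Delta f-\Gamma,$$
where $\Gamma$ involves only $f,\nabla f,\phi,\nabla\phi$. By (8) and Proposition 1, $\Gamma=aF(f)+O(\rho^{5/4})$. So $G=0$ is equivalent to
$$\Delta f=F(f)+\mathcal E,\qquad\mathcal E:=(M-\psi)^{-1}\Gamma-F(f)=O(\rho^{5/4}).$$
This is the fixed point equation
$$q=\mathcal T_\varepsilon(q):=\varepsilon^{-2}\big[F(f)-F(f^\varepsilon)-F'(f^\varepsilon)h+\mathcal E\big].$$
By Lemma 3, in both cases
$$|\mathcal T_\varepsilon(q)(t)|\le C(\|q\|^2+\varepsilon^{1/2})(1+t)^{-5/2}.\tag{10}$$
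Choose first $\eta_0$ and then $\varepsilon_0$ small. Then $\mathcal T_\varepsilon$ maps the closed ball of radius $\eta_0$ into the ball of radius $\eta_0/2$, and its fixed points satisfy $\|q\|\le C\varepsilon^{1/2}$.

For $\varepsilon\in[\varepsilon_1,\varepsilon_0]$ the functions $\mathcal T_\varepsilon(q)$ are locally equicontinuous, because $\nabla f$ and $\nabla\phi$ are. Since $5/2>9/4$, (10) shows that they form a precompact subset of $\mathcal Q$.

The map is also continuous in $(\varepsilon,q)$. Indeed, along a convergent sequence of parameters, $f$ converges in $C^2_{\rm loc}$, and $\phi$ converges in $C^1_{\rm loc}$ by compactness and uniqueness. Hence $\mathcal T_\varepsilon(q)$ converges pointwise, and by precompactness it converges in norm.

The degree of $I-\mathcal T_\varepsilon$ on the ball is $1$. The Leray–Schauder continuation theorem [11] gives the connected set of fixed points. ∎

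**Proof of Theorem C.** In Case II we obtain a solution $u=U+\phi$, where $\phi$ is uniformly small and tends to $0$ as $r\to\infty$. Moreover
$$f_j=\sqrt2\Big(j-\frac{k+1}2\Big)\log r+O(1).$$
On each vertical line, $u$ has a zero within distance $1$ of each $f_j$ and has no zeros elsewhere. This gives the formula for $D(R)$.

As $r\to\infty$, $u(y,\cdot)$ makes $k$ transitions between $-1+o(1)$ and $1-o(1)$ within $|z|\le C\log r$. Since $e\ge\sqrt{2W(u)}\,|u_z|$, we get $\Theta_\infty\ge k$. Theorem B, proved in Section 6, gives $\Theta_\infty\le k$. ∎

## 5. Proof of Theorem A

Take any solution $u=U+\phi$ given by Proposition 4 in Case I. By Lemma 3,
$$f=\kappa\log r+c+o(1),\qquad rf'\to\kappa,\qquad\kappa=\sqrt2+\alpha(q)=\sqrt2+O(\varepsilon^{1/2}).$$
Since $u=H(|z|-f)+O(\sqrt\rho)$, this is a two-end solution with growth rate $\kappa$. Since $h(0)=0$, we have $1+u(0)=4\varepsilon/\sqrt6+O(\varepsilon^2)$. It remains to compute $\kappa$.

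**The equation to second order.** We have
$$\langle\Delta_yU,Z\rangle=\operatorname{div}(M\nabla f)-\tfrac12M'|\nabla f|^2.$$
Here $\omega=\rho$ and $\delta+|\nabla f|^2\le C\rho$. So the equation $G=0$ and Lemma 2 give
$$\operatorname{div}\big((M-2\psi)\nabla f\big)=32\delta+384\delta^2\Lambda-16\delta\Lambda f'^2+O(\rho^2).\tag{11}$$
The remainder contains no logarithm.

Put $Y=rf'$, $J=(M-2\psi)Y$ and $Q=r^2\delta$, and let a dot denote $r\,d/dr$. The function $Y$ is bounded, and
$$\begin{aligned}J-2\sigma Y&=8\mu\delta\Lambda Y+O(\rho),\\ \dot J-32Q&=r^2\big(384\delta^2\Lambda-16\delta\Lambda f'^2+O(\rho^2)\big),\\ \dot Q&=(2-2\mu Y)Q.\end{aligned}$$

**A Pohozaev quantity.** Define
$$P=\frac\mu{2\sigma}J^2-2J+32Q,$$
which is a first integral of the unperturbed Liouville equation. We have $P(0)=0$. At infinity $Q\to0$ and $J\to2\sigma\kappa$, so
$$P(\infty)=2\sigma\mu\,\kappa(\kappa-\sqrt2).\tag{12}$$
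Differentiating, and using $\mu/\sigma=3/2$,
$$\begin{aligned}\dot P&=\Big(\frac\mu\sigma J-2\Big)(\dot J-32Q)+\frac{32\mu}\sigma\,Q\,(J-2\sigma Y)\\&=r^2\delta\Lambda\Big[(2\mu Y-2)(384\delta-16f'^2)+384\mu Y\delta\Big]+O(r^2\rho^2).\end{aligned}\tag{13}$$

We integrate (13) against $dr/r$. The remainder contributes $O(\varepsilon^2)$, because $\int_0^\infty\rho^2r\,dr=\varepsilon^2/2$.

In the main term, $\Lambda=2\log(1/\varepsilon)+O(\log(2+t))$, the bracket is $O(\rho)$, and $\delta\le C\varepsilon^2(1+t)^{-7/2}$. Replacing $\Lambda$ by $2\log(1/\varepsilon)$ therefore costs $O(\varepsilon^2)$. By Lemma 3, replacing $f$ by $f^\varepsilon$ then costs $O(\varepsilon^{5/2}\log(1/\varepsilon))$.

Put $\xi=t^2/(1+t^2)$. For $f^\varepsilon$, (9) gives
$$\mu Y=2\xi,\qquad\delta=\frac{\varepsilon^2}6(1-\xi)^2,\qquad f'^2=2\varepsilon^2\xi(1-\xi),\qquad\delta\,r\,dr=\frac{d\xi}{12}.$$
Hence $P(\infty)=\frac16\mathcal I\,\varepsilon^2\log(1/\varepsilon)+O(\varepsilon^2)$, where
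$$\begin{aligned}\mathcal I&=\int_0^1\Big[64(4\xi-2)(1-\xi)^2-32(4\xi-2)\xi(1-\xi)+128\xi(1-\xi)^2\Big]d\xi\\&=-\frac{64}3-0+\frac{32}3=-\frac{32}3.\end{aligned}$$
By (12),
$$4\sigma\big(1+O(\varepsilon^{1/2})\big)(\kappa-\sqrt2)=-\frac{16}9\varepsilon^2\log\frac1\varepsilon+O(\varepsilon^2).$$
Since $4/(9\sigma)=\sqrt2/3$, this is (2).

**An interval of rates.** Formula (2) holds uniformly over all the fixed points. Decreasing $\varepsilon_0$ if necessary, every fixed point at $\varepsilon_0$ has $\kappa\le\sqrt2-\varepsilon_0^2$. The function $\kappa=\sqrt2+\alpha(q)$ is continuous on the connected sets of Proposition 4, and its values at $\varepsilon_1$ tend to $\sqrt2$ as $\varepsilon_1\to0$. So every value in $(\sqrt2-\varepsilon_0^2,\sqrt2)$ is attained. ∎

## 6. Proof of Theorem B

We use four known facts about nonconstant bounded solutions of (1).

* **(F1)** Modica's inequality [14]: $|\nabla u|^2\le2W(u)$.
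* **(F2)** $e(x)\le C\exp(-c\operatorname{dist}(x,\{u=0\}))$. This follows from [7, Proposition 7], an exponential barrier, and (F1).
* **(F3)** If $\Theta_\infty<\infty$ and $R_i\to\infty$, then a subsequence of the measures $\sigma^{-1}R_i\,e(R_ix)\,dx$ converges to the weight of a stationary integral $m$-dimensional cone of density $\Theta_\infty$ ([8, Theorem 1] and the monotonicity formula). Such a cone, if supported in a half-space, is an integer multiple of the boundary hyperplane [15, §§36, 41].
* **(F4)** If $\Theta_\infty=1$, then $u=H(\nu\cdot x+c)$ for some unit vector $\nu$ [16, Theorem 11.1].

The stress tensor $T=eI-\nabla u\otimes\nabla u$ is divergence free. By (F1),
$$0\le T\le eI,\qquad\operatorname{tr}T\ge me.$$
The sign of the component $T_{zz}=e-u_z^2$ was exploited in [7], and (F3)–(F4) also conclude the proof in [10]. Our argument bounds $T_{zz}$ quantitatively and reads it as the Toda force between layers.

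### A weighted monotonicity formula

**Lemma 5.** *Let $0<R_0<R$, and let $\zeta(z)\ge0$ be convex and locally $C^{1,1}$. Put*
$$\gamma(s)=\big(\max(s,R_0)^{-m}-R^{-m}\big)_+,\qquad\Psi(x)=\int_{|x|}^\infty s\gamma(s)\,ds.$$
*Then*
$$R_0^{-m}\int_{B_{R_0}}\zeta e+\frac1m\int\Psi\,\zeta''\,T_{zz}\le R^{-m}\int_{B_R}\zeta e.\tag{14}$$

*Proof.* Test $\operatorname{div}T=0$ with the compactly supported Lipschitz field $\zeta\nabla\Psi-\Psi\nabla\zeta$. Since $T$ is symmetric, the mixed terms cancel, and
$$\int\Psi\zeta''T_{zz}=\int\zeta\,T:D^2\Psi.$$
With $\hat x=x/|x|$, and since $\gamma\ge0\ge\gamma'$,
$$T:D^2\Psi=-\gamma\operatorname{tr}T-|x|\gamma'\,T(\hat x,\hat x)\le-(m\gamma+|x|\gamma')e.$$
The right side equals $m\big(R^{-m}1_{B_R}-R_0^{-m}1_{B_{R_0}}\big)e$. ∎

By approximation, (14) without its middle term holds for every convex $\zeta\ge0$.

### Small vertical stress separates the layers

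Put $v=H^{-1}(u)$. By (F1), $|\nabla v|\le1$. Equation (1) becomes $\Delta v=-\mu u(1-|\nabla v|^2)$, so interior estimates give $|D^2v|\le C$. Moreover,
$$T_{zz}\ge W(u)(1-v_z^2),\qquad c\exp(-2\mu|v|)\le W(u)\le C\exp(-2\mu|v|).$$

**Lemma 6.** *There is $c_0=c_0(n)>0$ with the following property. Let $b>0$, and let $I$ be an open vertical segment of length at least $1$ with $\int_IT_{zz}\,dz\le c_0\exp(-2\mu b)$. Then every component of $I\cap\{|v|<b\}$ has length at most $4b$. Each component $I'$ compactly contained in $I$ contains exactly one zero $z'$ of $u$, contains $(z'-b,z'+b)$, and satisfies*
$$\int_{I'}(s-z)_+u_z^2\,dz\le\sigma(s-z')_++C\qquad\text{for all }s\in\mathbb R.\tag{15}$$

*Proof.* Suppose that $|v|\le b$ and $|v_z|<1/2$ at some point of $I$. Then $|v|\le b+1$ and $|v_z|\le3/4$ on a subinterval of fixed length. This gives $\int_IT_{zz}\ge c\exp(-2\mu b)$, which is impossible if $c_0$ is small.

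Hence $\frac12\le|v_z|\le1$ on each component, which bounds its length. On $I'$ the function $v$ runs monotonically between $-b$ and $b$, which gives the statements about $z'$.

By (F1) and monotonicity,
$$\int_{I'}u_z^2\le\int_{I'}\sqrt{2W(u)}\,|u_z|\le\sigma.$$
Also $u_z^2\le C\exp(-\mu|z-z'|)$ on $I'$, since $|v|\ge|z-z'|/2$ there. Now (15) follows from $(s-z)_+\le(s-z')_++|z-z'|$. ∎

### Conclusion of the proof

Fix $A'>A$, $t>0$ and $R_0>0$. Write $L=\log R$, and let $R\to\infty$ along a sequence on which $D(8R)\le A'L$. Constants below are independent of $R$. By (F2) we can fix $K>t$ so large that
$$e\le R^{-4}\quad\text{in }B_{4R}\cap\{z\le-KL\}.\tag{16}$$

**Step 1: the vertical stress is small on most lines.** Apply (14) with radii $1$ and $4R$, and with $\zeta=((K+4)L-z)_+^2$. By (16) and the boundedness of $e$, the right side is at most $CL^3$. On $B_{2R}$ we have $\Psi\ge cR^{2-m}$. With $I=\{|z|<(K+4)L\}$, it follows that
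$$\int_{|y|<R}\int_IT_{zz}\,dz\,dy\le CR^{m-2}L^3 .$$
Call $y$ *good* if $|y|<R$ and $\int_IT_{zz}\,dz\le L^6R^{-2}$. The remaining points of $\{|y|<R\}$ have measure at most $CR^mL^{-3}$.

**Step 2: the energy on a good line.** Define $b$ by $c_0\exp(-2\mu b)=L^6R^{-2}$, so that
$$2b=(\sqrt2+o(1))L .$$
Let $y$ be good. Since $b<L$, Lemma 6 shows that every component of $I\cap\{|v|<b\}$ meeting $[-KL,tL]$ is compactly contained in $I$. Their zeros $z_0<z_1<\cdots$ are at least $2b$ apart, so their number is bounded. They lie in $B_{8R}$, so
$$z_j\ge-A'L+2bj.$$
Outside these components, $u_z^2\le CL^6R^{-2}$ on $[-KL,tL]$. Using $e=T_{zz}+u_z^2$ and (15), we obtain
$$\int_{-KL}^{tL}(tL-z)\,e\,dz\le\sigma\sum_{j\ge0}\big((t+A')L-2bj\big)_++C.\tag{17}$$

**Step 3: the density bound.** Apply (14), without its middle term, with radii $R_0$ and $R$ and with $\zeta=(tL-z)_+$. On each line that is not good, the integral in (17) is at most $CL^2$. These lines therefore contribute $o(R^m)$ to $\int_{B_R}\zeta e$. By (16), so does the region $z<-KL$.

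Divide by $\sigma\omega_mL$, let $R\to\infty$ along the sequence, and then let $R_0\to\infty$. This gives
$$t\,\Theta_\infty\le\sum_{j\ge0}\big(t+A'-\sqrt2\,j\big)_+\qquad\text{for every }t>0.\tag{18}$$
In particular, $\Theta_\infty<\infty$.

**Step 4: quantization.** Blow down along the same sequence. By (16), the cone in (F3) is supported in $\{z\ge0\}$. So $\Theta_\infty=k$ is an integer, and $k\ge1$ because $u$ is nonconstant.

If $A'<\sqrt2k$, take $t=\sqrt2k-A'$ in (18). This gives
$$k(\sqrt2k-A')\le\sqrt2\,\frac{k(k+1)}2,\qquad\text{that is,}\qquad A'\ge\frac{k-1}{\sqrt2}.$$
If $A'\ge\sqrt2k$, the last inequality is trivial. Letting $A'\downarrow A$ yields $k\le1+\sqrt2A$.

If $A<1/\sqrt2$, then $k=1$, and (F4) gives $u=H(\nu\cdot x+c)$. Finiteness of $A$ forces $\nu$ to be vertical. ∎
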